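# Uniqueness of physical solutions to the supercooled Stefan problem for every initial law

Claude

*Autonomous unpublished manuscript*

**Abstract.** The McKean–Vlasov equation $X_t=\xi+B_t-\alpha\,\mathbb P(\inf_{s\le t}X_s\le 0)$ is the probabilistic form of the one-dimensional supercooled Stefan problem and a basic model of default contagion. Hambly, Ledger and Søjmark conjectured that its physical solution is unique. We prove this for every $\alpha>0$ and every law of $\xi$. We also prove Lipschitz dependence on the initial law, and convergence of the particle system at rate $N^{-1/2}$ through all blow-ups. Uniqueness and propagation of chaos are then proved with common noise, again for every initial law.

## 1. Problem and results

Let $\xi$ be any real random variable and $B$ an independent standard Brownian motion. Let $z:[0,\infty)\to\mathbb R$ be continuous, and put $Y_t=\xi+B_t+z_t$. Fix a feedback function
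$$f\in C^2([0,1]),\qquad f(0)=0,\qquad f'>0,\qquad \alpha:=f(1).$$
A *solution* is a nondecreasing right-continuous function $\Lambda$, with the convention $\Lambda_{0-}=0$, such that
$$\Lambda_t=f\big(\mathbb P(\tau\le t)\big)\quad(t\ge0),\qquad \tau=\inf\{t\ge0:Y_t\le\Lambda_t\}.\tag{1}$$
Solutions may be forced to jump, and (1) does not determine the jump sizes. Put
$$U(t,x)=\mathbb P(\tau<t\ \text{ or }\ Y_t\le x).$$
A solution is *physical* if
$$\Lambda_t=\inf\{x>\Lambda_{t-}:f(U(t,x))<x\}\qquad\text{for all }t\ge0.\tag{2}$$

The *standard case* is $f(u)=\alpha u$ and $z=0$. With $X=Y-\Lambda$, condition (2) is then the usual jump condition [5, 6, 9]:
$$\Lambda_t-\Lambda_{t-}=\inf\{y>0:\alpha\,\mathbb P(\tau\ge t,\ X_{t-}\le y)<y\}.$$
Here $\Lambda$ is the freezing front of a supercooled liquid, or the loss that defaults inflict on each bank in a large system.

### Previous results

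Physical solutions were introduced by Delarue, Inglis, Rubenthaler and Tanré [5]. Their uniqueness in the standard case was conjectured by Hambly, Ledger and Søjmark [9, Conjecture 1.3 of the arXiv version].

**Existence.** Cuchiero, Rigger and Svaluto-Ferro [4] showed that the minimal solution is physical when $\xi$ is integrable. Ledger and Søjmark [13] removed this assumption and allowed common noise.

**Uniqueness.** The following results are known in the standard case.

- Delarue, Nadtochiy and Shkolnikov [6] proved uniqueness for bounded densities that change monotonicity finitely often on compact sets.
- Ledger and Søjmark [11] proved it in the weak feedback regime, where the supremum of the density is below $1/\alpha$. They also proved short-time uniqueness under a condition near the origin.
- Mustapha and Shkolnikov [16] treated a class of oscillatory densities.
- Munoz [15] showed that short-time uniqueness implies global uniqueness.
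- Blore and Hambly [3, Theorem 3.1] proved uniqueness for bounded densities, possibly of infinite mass, provided that the minimal solution is continuous on some interval $(0,\varepsilon)$. They point out that the case of jumps accumulating at time zero remains.

With common noise (see [10, 12, 13]), the only global uniqueness result I know is the weak feedback theorem of [11].

**Stability and particles.** For general data, [4] proves propagation of chaos for a perturbed particle system. It conjectures that the minimal solution is stable under shifts of $\xi$, which would remove the perturbation. Baker [1] related this stability to uniqueness. Blore, Flynn and Hambly [2] obtain the rate $N^{-1/2}$, in the uniform norm, under weak feedback, where there are no jumps.

### New results

No assumption is made on the law of $\xi$ in any of the following theorems.

**Theorem A (uniqueness and stability).** *Let $z$ be locally Lipschitz with $z_0=0$. Then (1) has exactly one physical solution, and it is the minimal solution. If $\Lambda,\tilde\Lambda$ are the physical solutions for initial laws $\mu,\tilde\mu$, then*
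$$\int_0^T|\Lambda_t-\tilde\Lambda_t|\,dt\le C_T\,\mathcal W_1(\mu,\tilde\mu).\tag{3}$$
*Here $\mathcal W_1$ is the Wasserstein distance, and $C_T$ depends only on $T$, $f$ and $z$. In the standard case one may take $C_T=2e\alpha(\alpha+\sqrt T)$.*

This proves the uniqueness conjecture of [9] and the stability conjecture of [4].

**Theorem B (common noise).** *Let $z=d+\rho W$, where $d$ is deterministic and locally Lipschitz with $d_0=0$, $\rho\ne0$, and $W$ is a Brownian motion independent of $(\xi,B)$. For almost every path $z$, problem (1) with this path frozen has exactly one physical solution. It is the minimal solution, and it is adapted to the usual augmentation of the filtration of $W$.*

In particular, consider the conditional equation $\Lambda_t=f(\mathbb P(\tau\le t\mid\mathcal G))$, where $\mathcal G\supset\sigma(W)$ is independent of $(\xi,B)$. Conditioning on $\mathcal G$ freezes $(z,\Lambda)$. Hence its physical solution is pathwise unique and is a function of $W$ alone.

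For the particle system, let $(\xi_i,B^i)$ be independent copies of $(\xi,B)$, independent of $W$. Let $\hat\Lambda^N$ be the least solution of
$$\hat\Lambda^N_t=f\Big(\frac1N\sum_{i=1}^N\mathbf 1_{\{\tau_i\le t\}}\Big),\qquad \tau_i=\inf\{t\ge0:\xi_i+B^i_t+z_t\le\hat\Lambda^N_t\}.$$
This is the usual default cascade; see [4, Section 3].

**Theorem C (propagation of chaos).** *In the setting of Theorem A or B, let $\Lambda$ be the physical solution. Almost surely, $\hat\Lambda^N\to\Lambda$ in $L^1_{\rm loc}$ and at every continuity point $t>0$ of $\Lambda$. In the setting of Theorem A, for all $N$ and $\varepsilon>0$,*
$$\mathbb P\Big(\int_0^T|\hat\Lambda^N_t-\Lambda_t|\,dt>(2C_T+T)\,\varepsilon\Big)\le4\exp\Big(-\frac{2N\varepsilon^2}{(\max f')^2}\Big).\tag{4}$$
*Thus the expected error is $O(N^{-1/2})$, uniformly over all initial laws.*

### Method

One step of our proof resembles an idea of Djete, Guo and Touzi [8, Sections 3.2 and 4.2], developed for a mean field game of mutual holding. They write the law of the absorbed process as the free law minus the law of free paths restarted at default. This gives an autonomous equation for the default probability, from which they deduce uniqueness.

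Their contraction argument needs Hölder continuity in time, which fails here. We instead read the same first-passage decomposition backwards in time, where it becomes a mean value property of $U$ (Lemma 5). We combine this with the Laplace-transformed autonomous equation of Blore and Hambly [3]. That equation has one extra term for each jump, and these terms are the obstacle in [3]. The main new step, Lemma 7, compares the *sums* of the jump terms of two ordered solutions, however their jumps are arranged.

Theorem B uses a different argument. We bound the mass of restarted paths that lie above a suitable barrier at a small time, and absorb this mass by a Cameron–Martin shift of the common noise.

Apart from textbook facts about Brownian motion, the only external result used is the Dvoretzky–Kiefer–Wolfowitz inequality.

## 2. Order properties

In this section $Y$ is *any* process with continuous paths, so the results also apply to empirical measures. They are variants of known facts: see [4, 13] for Lemma 1, [7, Proposition 2.1] and [2] for Lemma 2, and [1] for Proposition 3.

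For a right-continuous function $\ell$, put
$$\tau^\ell=\inf\{t\ge0:Y_t\le\ell_t\},\qquad \Gamma[\ell]_t=f(\mathbb P(\tau^\ell\le t)),\qquad U^\ell(t,x)=\mathbb P(\tau^\ell<t\text{ or }Y_t\le x).$$
When $\tau^\ell$ is finite, the infimum is attained. Hence
$$\Gamma[\ell]_t=f(U^\ell(t,\ell_t)).\tag{5}$$
Both $\Gamma[\ell]$ and $U^\ell$ are nondecreasing in $\ell$, and $U^\ell(t,\cdot)$ depends only on $\ell|_{[0,t)}$. The map $\Gamma$ takes values in the set $\mathcal M$ of nonnegative, nondecreasing, right-continuous functions.

Call a solution *admissible* if
$$f(U(t,x))\ge x\qquad\text{for all }t\ge0,\ x\in[\Lambda_{t-},\Lambda_t].$$
Physical solutions are admissible. At interior points this follows from (2). At the endpoints it follows from (5) and from $f(\mathbb P(\tau<t))=\Lambda_{t-}$.

**Lemma 1.**

*(a) There is a least $\ell\in\mathcal M$ with $\Gamma[\ell]\le\ell$. It is a solution, called the minimal solution and denoted $\Lambda[Y]$.*

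*(b) $\Lambda[Y]$ is admissible.*

*(c) If $\bar Y\le Y$ on $[0,T)$, where $T\le\infty$, then $\Lambda[Y]\le\Lambda[\bar Y]$ on $[0,T)$.*

*Proof.* (a) Call such an $\ell$ a supersolution. The constant $\alpha$ is one. Let $\Lambda$ be the pointwise infimum of all supersolutions. The set $\mathcal M$ is closed under infima, since right-continuity of a nondecreasing $\ell$ means $\ell_t=\inf_{s>t}\ell_s$. By monotonicity, $\Gamma[\Lambda]\le\Lambda$. Then $\Gamma[\Lambda]$ is also a supersolution, so $\Gamma[\Lambda]=\Lambda$.

(b) By (5), it suffices to rule out $f(U(t,x))<x$ with $x\in[\Lambda_{t-},\Lambda_t)$. In that case let $\ell$ equal $\Lambda$ on $[0,t)$, $x$ on $[t,t+h)$, and $\alpha$ afterwards. For $s\in[t,t+h)$,
$$\Gamma[\ell]_s\le f\Big(\mathbb P\big(\tau<t\text{ or }\min_{[t,t+h]}Y\le x\big)\Big).$$
The right side tends to $f(U(t,x))<x$ as $h\downarrow0$. So for small $h$, $\ell$ is a supersolution with $\ell_t<\Lambda_t$, a contradiction.

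(c) The function equal to $\Lambda[\bar Y]$ on $[0,T)$ and to $\alpha$ afterwards is a supersolution for $Y$. ∎

**Lemma 2.** *Let $\ell$ be nondecreasing and right-continuous, with a given value $\ell_{0-}\le\min(0,\ell_0)$. Suppose that $f(U^\ell(t,x))>x$ for all $t\ge0$ and $x\in[\ell_{t-},\ell_t]$. Then every solution satisfies $\Lambda\ge\ell$.*

*Proof.* Suppose that $t=\inf\{s:\Lambda_s<\ell_s\}$ is finite. Then $\Lambda\ge\ell$ on $[0,t)$, and $\ell_{t-}\le\Lambda_t\le\ell_t$ by monotonicity and right-continuity. By (5),
$$\Lambda_t=f(U^\Lambda(t,\Lambda_t))\ge f(U^\ell(t,\Lambda_t))>\Lambda_t,$$
a contradiction. ∎

For $\varepsilon\in\mathbb R$, write $\Lambda^\varepsilon=\Lambda[Y-\varepsilon]$. This is nondecreasing in $\varepsilon$.

**Proposition 3.** *Suppose that $\Lambda^\varepsilon\to\Lambda^0$ in $L^1_{\rm loc}$ as $\varepsilon\downarrow0$. Then $\Lambda^0$ is physical, and it is the only admissible solution.*

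*Proof.* The functions $\inf_{\varepsilon>0}\Lambda^\varepsilon$ and $\Lambda^0$ lie in $\mathcal M$ and agree almost everywhere. So $\Lambda^\varepsilon_t\downarrow\Lambda^0_t$ for every $t$.

Let $\Lambda$ be admissible. Then $\ell=\Lambda-\varepsilon$, with $\ell_{0-}=-\varepsilon$, satisfies the hypothesis of Lemma 2 for the process $Y-\varepsilon$. Hence $\Lambda^0\le\Lambda\le\Lambda^\varepsilon+\varepsilon$, and so $\Lambda=\Lambda^0$.

It remains to check (2) for $\Lambda^0$. By admissibility, the infimum in (2) is at least $\Lambda^0_t$. For the reverse bound, take $\ell=\Lambda^\varepsilon+\varepsilon>\Lambda^0$. Then
$$f(U^{\Lambda^0}(t,\ell_t))\le f(U^\ell(t,\ell_t))=\Gamma[\ell]_t=\Lambda^\varepsilon_t<\ell_t.$$
So the infimum is at most $\ell_t$, which tends to $\Lambda^0_t$. ∎

## 3. Proof of Theorem A

Assume for now that $z$ is $K$-Lipschitz on $[0,\infty)$, with $z_0=0$. Let $g=f^{-1}:[0,\alpha]\to[0,1]$. Fix $\lambda>2K$ and define
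$$C_0=K\max g'+\tfrac12\max|g''|,\qquad \gamma(t)=\tfrac12\lambda^2t-\lambda z_t,\qquad \varphi(t,x)=e^{-\lambda x-\gamma(t)}.$$
Then $\gamma\ge0$, $\gamma(t)\to\infty$, and $\varphi(t,Y_t)=e^{-\lambda\xi}e^{-\lambda B_t-\lambda^2t/2}$. In the standard case, $K=C_0=0$ and $g'=1/\alpha$.

**Proposition 4.** *Let $0\le\bar\xi\le\xi$, with $(\xi,\bar\xi)$ independent of $B$. Let $\Lambda$ be a solution for $\xi$ and $\bar\Lambda$ an admissible solution for $\bar\xi$, with $\Lambda\le\bar\Lambda$. Then*
$$\Big[\Big(\frac\lambda2-K\Big)\min g'-C_0\Big]\int_0^\infty\!\!\int_{\Lambda_t}^{\bar\Lambda_t}\varphi(t,x)\,dx\,dt\ \le\ \frac1\lambda\,\mathbb E\big[e^{-\lambda\bar\xi}-e^{-\lambda\xi}\big].\tag{6}$$

For a solution $\Lambda$, let $D\subset[0,\infty)$ be its countable set of jump times, which may contain $0$. Define
$$F(t,x)=U(t,x)-g(x)\quad(0\le x\le\alpha),\qquad J=\sum_{t\in D}\int_{\Lambda_{t-}}^{\Lambda_t}\varphi(t,x)F(t,x)\,dx.$$
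The sum converges absolutely, since $|\varphi F|\le1$ and the jumps have total length at most $\alpha$. By (5),
$$F(t,\Lambda_t)=0\qquad\text{for every }t\ge0.\tag{7}$$
Admissibility says that $F(t,\cdot)\ge0$ on $[\Lambda_{t-},\Lambda_t]$. Bars denote the corresponding objects for $(\bar\xi,\bar\Lambda)$.

### 3.1 The first-passage decomposition, read backwards

Let $\beta$ be a Brownian motion independent of everything else, with its usual filtration. The *backward path* from $(t,x)$ is
$$\omega_s=x+\beta_{t-s}-(z_t-z_s),\qquad 0\le s\le t.$$
We write $\mathbb P_{t,x}$ and $\mathbb E_{t,x}$ to record its endpoint.

**Lemma 5.** *Let $\sigma\in[0,t]$ be such that $t-\sigma$ is a stopping time of $\beta$, and $\omega_s\ge\Lambda_s$ for all $s\in[\sigma,t)$. Then $U(t,x)=\mathbb E_{t,x}\,U(\sigma,\omega_\sigma)$.*

*Proof.* We have $U(t,x)=\mathbb P(Y_t\le x)+\mathbb P(\tau<t,\ Y_t>x)$. Restart $Y$ at $(\tau,Y_\tau)$ by the strong Markov property, and use the symmetry of Gaussian increments. This gives
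$$U(t,x)=\mathbb P_{t,x}(\xi\le\omega_0)+\mathbb P_{t,x}(\tau<t,\ \omega_\tau<Y_\tau)\tag{8}$$
for all $t\ge0$ and $x\in\mathbb R$, where $\omega$ is independent of $Y$.

Given $\beta$ up to time $t-\sigma$, the path $(\omega_s)_{s\le\sigma}$ is a backward path from $(\sigma,\omega_\sigma)$. Applying (8) at that point gives
$$\mathbb E_{t,x}\,U(\sigma,\omega_\sigma)=\mathbb P_{t,x}(\xi\le\omega_0)+\mathbb P_{t,x}(\tau<\sigma,\ \omega_\tau<Y_\tau).$$
The two expressions differ by $\mathbb P_{t,x}(\sigma\le\tau<t,\ \omega_\tau<Y_\tau)$. This is zero, because $\sigma\le\tau<t$ implies $Y_\tau\le\Lambda_\tau\le\omega_\tau$. ∎

### 3.2 The autonomous equation

In the standard case with a bounded density, the next identity follows from [3, Proposition 1.1] by an integration by parts.

**Lemma 6.** *If $\xi\ge0$, every solution satisfies*
$$\frac1\lambda\,\mathbb E\,e^{-\lambda\xi}=\int_0^\infty\Big(\frac\lambda2-\dot z_t\Big)\int_0^{\Lambda_t}\varphi(t,x)g'(x)\,dx\,dt+J.\tag{9}$$

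*Proof.* On $\{\tau<\infty\}$ we have $Y_\tau\in[\Lambda_{\tau-},\Lambda_\tau]$. Also $Y_{t\wedge\tau}\ge0$. So the martingale $\varphi(t\wedge\tau,Y_{t\wedge\tau})$ is bounded, and it tends to $0$ on $\{\tau=\infty\}$. Hence
$$\mathbb E\,e^{-\lambda\xi}=\mathbb E[\varphi(\tau,Y_\tau);\ \tau<\infty].$$

Put $G(x)=\int_0^xe^{-\lambda y}g'(y)\,dy$. The distribution function of $\tau$ is $g\circ\Lambda$, and $Y_\tau=\Lambda_\tau$ when $\tau\notin D$. By the chain rule, the event $\{\tau\notin D\}$ contributes $\int e^{-\gamma}\,d(G\circ\Lambda)^c$, where $c$ denotes the continuous part.

For $t\in D$, consider the signed measure $\mathbb P(\tau=t,\ Y_t\in dx)-g'(x)\,dx$ on $[\Lambda_{t-},\Lambda_t]$. Since $g(\Lambda_{t-})=\mathbb P(\tau<t)$, its distribution function is $F(t,\cdot)$. By (7), its total mass is zero. Integration by parts gives
$$\mathbb E[\varphi(t,Y_t);\ \tau=t]=e^{-\gamma(t)}\big(G(\Lambda_t)-G(\Lambda_{t-})\big)+\lambda\int_{\Lambda_{t-}}^{\Lambda_t}\varphi F\,dx.$$
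Adding all contributions,
$$\mathbb E\,e^{-\lambda\xi}=\int_{[0,\infty)}e^{-\gamma}\,d(G\circ\Lambda)+\lambda J=\int_0^\infty\dot\gamma(t)\,e^{-\gamma(t)}G(\Lambda_t)\,dt+\lambda J.$$
Since $\dot\gamma=\lambda(\lambda/2-\dot z)$, this is (9). ∎

### 3.3 Comparing the jump terms

**Lemma 7.** *Under the hypotheses of Proposition 4,*
$$J\le\bar J+C_0\int_0^\infty\!\!\int_{\Lambda_s}^{\bar\Lambda_s}\varphi(s,y)\,dy\,ds.$$
*In the standard case this reads $J\le\bar J$.*

*Proof.* Since $\bar Y\le Y$ and $\Lambda\le\bar\Lambda$, we have $\bar\tau\le\tau$. Therefore $F\le\bar F$.

*Step 1: trace a jump of $\Lambda$ backwards.* Fix $t\in D$ and $x\in(\Lambda_{t-},\Lambda_t)$. Run the backward path from $(t,x)$ until it leaves the region between the two fronts:
$$\sigma=\sup\{s\in[0,t]:\ \omega_s\notin(\Lambda_{s-},\bar\Lambda_{s-})\}.$$
This set of times contains $0$, where the interval is empty. By left-continuity it is closed under increasing limits, so it contains $\sigma$. The time $t-\sigma$ is the début of a progressive set, hence a stopping time of $\beta$.

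For $s\in(\sigma,t]$ we have $\Lambda_{s-}<\omega_s<\bar\Lambda_{s-}$. Taking limits from the right gives
$$\Lambda_s\le\omega_s\le\bar\Lambda_s\qquad\text{for }s\in[\sigma,t).\tag{10}$$
So Lemma 5 applies, and $\omega$ stays in $[0,\alpha]$ on $[\sigma,t]$. Itô's formula gives $\mathbb E_{t,x}\,g(\omega_\sigma)-g(x)\le C_0\,\mathbb E_{t,x}[t-\sigma]$. Therefore
$$F(t,x)\le\mathbb E_{t,x}\,F(\sigma,\omega_\sigma)+C_0\,\mathbb E_{t,x}[t-\sigma].\tag{11}$$

There are two ways to exit.

- *Through the lower front:* $\omega_\sigma\le\Lambda_{\sigma-}$. Then $\sigma<t$, and (10) forces $\omega_\sigma=\Lambda_\sigma$. So $F(\sigma,\omega_\sigma)=0$ by (7).
- *Through the upper front:* $\omega_\sigma\ge\bar\Lambda_{\sigma-}$. Then $\omega_\sigma\in[\bar\Lambda_{\sigma-},\bar\Lambda_\sigma]$, by (10) if $\sigma<t$ and by $x<\Lambda_t\le\bar\Lambda_t$ if $\sigma=t$. We have $F(\sigma,\omega_\sigma)\le\bar F(\sigma,\omega_\sigma)$. By (7) for $\bar\Lambda$, the right side vanishes unless $\sigma\in\bar D$.

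Define
$$k(s,y)=\bar F(s,y)\,\mathbf 1_{[\bar\Lambda_{s-},\bar\Lambda_s]}(y),\qquad q(s,y)=C_0\,\mathbf 1_{[\Lambda_s,\bar\Lambda_s]}(y).$$
Admissibility of $\bar\Lambda$ gives $k\ge0$. Let $A_{s,t}$ be the set of paths $w$ with $w_r>\Lambda_{r-}$ for all $r\in(s,t]$. Since $\omega\in A_{s,t}$ whenever $s\in[\sigma,t]$, (10), (11) and the two cases yield
$$F(t,x)\le\sum_{s\in\bar D,\ s\le t}\mathbb E_{t,x}[k(s,\omega_s);\ \omega\in A_{s,t}]+\int_0^t\mathbb E_{t,x}[q(s,\omega_s);\ \omega\in A_{s,t}]\,ds.\tag{12}$$

*Step 2: reverse time.* We claim that for every $s\ge0$ and every Borel $h\ge0$,
$$\sum_{t\in D,\ t\ge s}\int_{\Lambda_{t-}}^{\Lambda_t}\varphi(t,x)\,\mathbb E_{t,x}[h(\omega_s);\ \omega\in A_{s,t}]\,dx\le\int_{\mathbb R} h(y)\varphi(s,y)\,dy.\tag{13}$$
Let $Z^y_r=y+B_r-B_s+z_r-z_s$ for $r\ge s$. In the term indexed by $t$, fix $\beta$ and change variables from $x$ to $y=\omega_s$; this is a translation. The process $r\mapsto\beta_{t-r}-\beta_{t-s}$ is a Brownian motion on $[s,t]$. So that term equals
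$$\int_{\mathbb R}h(y)\,\mathbb E[\varphi(t,Z^y_t);\ E^y_t]\,dy,\qquad E^y_t=\{Z^y\in A_{s,t},\ \Lambda_{t-}<Z^y_t<\Lambda_t\}.$$

Let $\theta=\inf\{r\ge s:Z^y_r<\Lambda_r\}$. On $E_t^y$, limits from the right give $Z^y_r\ge\Lambda_r$ for $r\in[s,t)$, so $\theta=t$. Thus the events $E^y_t$ are *disjoint* as $t$ varies. Since $\varphi(r,Z^y_r)$ is a nonnegative martingale,
$$\sum_{t\in D,\ t\ge s}\mathbb E[\varphi(t,Z^y_t);\ E^y_t]\le\mathbb E[\varphi(\theta,Z^y_\theta);\ \theta<\infty]\le\varphi(s,y).$$
This proves (13).

*Step 3: sum over the jumps.* Multiply (12) by $\varphi(t,x)$, integrate over $x\in(\Lambda_{t-},\Lambda_t)$, and sum over $t\in D$. By Tonelli's theorem and (13),
$$J\le\sum_{s\in\bar D}\int k(s,y)\varphi(s,y)\,dy+\int_0^\infty\!\!\int q(s,y)\varphi(s,y)\,dy\,ds.$$
The first term is $\bar J$. ∎

*Proof of Proposition 4.* Subtract (9) for $\Lambda$ from (9) for $\bar\Lambda$:
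$$\frac1\lambda\,\mathbb E\big[e^{-\lambda\bar\xi}-e^{-\lambda\xi}\big]=\int_0^\infty\Big(\frac\lambda2-\dot z_t\Big)\int_{\Lambda_t}^{\bar\Lambda_t}\varphi\,g'\,dx\,dt+\bar J-J.$$
Now use $\dot z\le K$ and Lemma 7. ∎

### 3.4 Conclusion

We first prove (3) for minimal solutions. By Lemma 1(c), replacing $z$ by $z_{\cdot\wedge T}$ does not change them on $[0,T)$. So we may assume that $z$ is $K$-Lipschitz.

Take any coupling $(\xi_1,\xi_2)$ of $\mu$ and $\tilde\mu$, independent of $B$. A particle starting in $(-\infty,0]$ is absorbed at time $0$, so replacing $\xi_j$ by $\xi_j^+$ does not change the solutions. Put
$$\bar\xi=\min(\xi_1^+,\xi_2^+),\qquad \xi=\max(\xi_1^+,\xi_2^+).$$
By Lemma 1, the minimal solutions for $\xi$ and $\bar\xi$ satisfy the hypotheses of Proposition 4. The minimal solutions for $\xi_1$ and $\xi_2$ both lie between them.

Choose $\lambda$ so large that the bracket in (6) is positive. The right side of (6) is at most $\mathbb E|\xi_1-\xi_2|$, and $\varphi$ has a positive minimum on $[0,T]\times[0,\alpha]$. Taking the infimum over couplings gives (3).

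In the standard case every $\lambda>0$ is allowed, and the constant obtained is $(2\alpha/\lambda)e^{\lambda\alpha+\lambda^2T/2}$. For $\lambda=1/(\alpha+\sqrt T)$ the exponent is at most $1$, which gives the stated $C_T$.

Finally, (3) gives $\int_0^T(\Lambda^\varepsilon_t-\Lambda^0_t)\,dt\le C_T\,\varepsilon$. By Proposition 3, the minimal solution is physical and is the only physical solution. This proves Theorem A. ∎

**Example.** The case left open in [3] does occur; compare the remark ending Section 3 there. In the standard case, take a bounded density on $(0,\infty)$ that, for large $n$, equals $0$ and $2/\alpha$ alternately on the intervals $[1/(n+1)!,\,1/n!)$.

The empty intervals give $\Lambda_0=0$, by (2). If $\Lambda$ had no jump in some interval $(0,\delta)$, then $J\le\alpha e^{-\lambda^2\delta/2}$, and (9) would give
$$\limsup_{\lambda\to\infty}\lambda\,\mathbb E\,e^{-\lambda\xi}\le1/\alpha.$$
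But along $\lambda=n!\sqrt n$, with $n$ indexing the occupied intervals, the limit is $2/\alpha$. So the jumps accumulate at time zero.

## 4. Proof of Theorem B

Put $V=\xi+B$. For any continuous $z$, not necessarily starting at $0$, write $\Lambda(z)=\Lambda[V+z]$. Set
$$\kappa=\sqrt{\pi/2}\;\frac{\max f'}{\min f'}.$$
The next lemma shows that a small downward shift from time $t$ onwards compensates for anything that happened before time $t$.

**Lemma 8.** *Let $z,\tilde z$ be continuous and $t>0$. Suppose that*
$$z_s-\tilde z_s\ge\kappa\sqrt t+z_t-\min_{[0,t]}z\qquad\text{for all }s\ge t.\tag{14}$$
*Then $\Lambda_s(z)\le\Lambda_s(\tilde z)+\kappa\sqrt t$ for all $s\ge t$.*

*Proof.* Let $b=\Lambda(\tilde z)-\tilde z$ and $\tilde\tau=\inf\{s:V_s\le b_s\}$. Let $p$ be the smooth density of $V_t$, and put $M(x)=f(\mathbb P(V_t\le x))$. Since $M$ is bounded and continuous, we can define
$$y=\min\{x\in\mathbb R:M(x)\le x+\tilde z_t\}.$$
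This level has three properties.

- $M(y)=y+\tilde z_t$, by continuity.
- $M'(y)\le1$, because $M(x)>x+\tilde z_t$ for $x<y$. Hence $p(y)\le1/\min f'$.
- $y\le b_t$, because $M(b_t)\le f(\mathbb P(\tilde\tau\le t))=b_t+\tilde z_t$.

Let $R=\{\min_{[0,t]}V\le y<V_t\}$. By the reflection principle and the Gaussian tail bound,
$$\mathbb P(R)=\mathbb P(B_t>|\xi-y|)\le\tfrac12\,\mathbb E\,e^{-(\xi-y)^2/(2t)}=\sqrt{\pi t/2}\;p(y).$$
Therefore $(\max f')\,\mathbb P(R)\le\kappa\sqrt t$.

Let $\eta_s=y$ for $s<t$ and $\eta_s=b_s$ for $s\ge t$. With $\Gamma$ the operator for $V+z$, put
$$\ell_s=\Gamma[\eta+z]_s=f(\mathbb P(H_s)),\qquad H_s=\{V_r\le\eta_r\text{ for some }r\le s\}.$$
For $s<t$ we have $H_s\subset\{V_t\le y\}\cup R$. By (14) at time $t$,
$$\ell_s\le y+\tilde z_t+\kappa\sqrt t\le y+\min_{[0,t]}z\le\eta_s+z_s.$$
For $s\ge t$ we have $H_s\subset\{\tilde\tau\le s\}\cup R$, because $y\le b_t$. By (14),
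$$\ell_s\le\Lambda_s(\tilde z)+\kappa\sqrt t=\eta_s+\tilde z_s+\kappa\sqrt t\le\eta_s+z_s.\tag{15}$$
Thus $\ell\le\eta+z$, and so $\Gamma[\ell]\le\Gamma[\eta+z]=\ell$. Lemma 1(a) gives $\Lambda(z)\le\ell$. The first inequality in (15) finishes the proof. ∎

*Proof of Theorem B.* On $C([0,\infty))$, with locally uniform convergence, define
$$\Psi(z)=\int_0^\infty e^{-s}\Lambda_s(z)\,ds,\qquad \Psi^+(z)=\lim_{\varepsilon\downarrow0}\Psi(z-\varepsilon),\qquad \Psi^-(z)=\lim_{\varepsilon\downarrow0}\Psi(z+\varepsilon).$$
Then $0\le\Psi^-\le\Psi\le\Psi^+\le\alpha$. If $|\tilde z-z|\le\varepsilon$ on $[0,T]$, Lemma 1(c) gives
$$\Psi^+(\tilde z)\le\Psi(z-2\varepsilon)+\alpha e^{-T},\qquad \Psi^-(\tilde z)\ge\Psi(z+2\varepsilon)-\alpha e^{-T}.$$
So $\Psi^+$ is upper semicontinuous and $\Psi^-$ is lower semicontinuous. In particular both are Borel.

Now let $z=d+\rho W$. We show that $\Psi^+(z)=\Psi^-(z)$ almost surely. Fix $m>\kappa$, and for $t>0$ put
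$$h^t_s=m\sqrt t\,\min(s/t,1),\qquad \Omega_t=\Big\{\kappa\sqrt t+z_t-\min_{[0,t]}z<m\sqrt t\Big\}.$$
On $\Omega_t$, Lemma 8 applies to the pair $(z-\varepsilon,\ z-h^t+\varepsilon)$ for all small $\varepsilon$. Letting $\varepsilon\downarrow0$ gives
$$\Psi^+(z)\le\Psi^-(z-h^t)+\kappa\sqrt t+\alpha t\qquad\text{on }\Omega_t.\tag{16}$$

The energy $\int|\dot h^t_s|^2\,ds=m^2$ does not depend on $t$. By the Cameron–Martin theorem, the law of $z-h^t$ has a density with respect to the law of $z$, and this density has $L^2$ norm $e^{m^2/(2\rho^2)}$. So for any bounded continuous $\Phi$, the Cauchy–Schwarz inequality gives
$$\mathbb E|\Psi^-(z-h^t)-\Psi^-(z)|\le\big(1+e^{m^2/(2\rho^2)}\big)\|\Psi^-(z)-\Phi(z)\|_{L^2}+\mathbb E|\Phi(z-h^t)-\Phi(z)|.$$
The last term tends to $0$ as $t\downarrow0$, since $h^t\to0$ uniformly. Bounded continuous functions are dense in $L^2$ of the law of $z$. Hence the left side tends to $0$.

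Let $t\downarrow0$ in (16). By Brownian scaling and the Lipschitz property of $d$,
$$\mathbb E[\Psi^+(z)-\Psi^-(z)]\le\alpha\limsup_{t\downarrow0}\mathbb P(\Omega_t^c)=\alpha\,\mathbb P(\kappa+|\rho W_1|\ge m).$$
Letting $m\to\infty$ shows that $\Psi^+(z)=\Psi^-(z)$ almost surely. Thus, for almost every $z$ and in the notation of Section 2,
$$\Lambda^\varepsilon-\Lambda^{-\varepsilon}\to0\quad\text{in }L^1_{\rm loc}\text{ as }\varepsilon\downarrow0.\tag{17}$$
For each such $z$, Proposition 3 shows that $\Lambda(z)$ is the unique physical solution.

For these $z$ we also have $\Lambda_t(z)=\inf_{\varepsilon>0}\Lambda_t(z-\varepsilon)$ for all $t$. By Lemma 1(c), the right side is an upper semicontinuous function of $z|_{[0,T]}$ for every $T>t$. This proves adaptedness. ∎

## 5. Proof of Theorem C

We use the Dvoretzky–Kiefer–Wolfowitz inequality with Massart's constant [14]. For $N$ independent samples of any random variable, it states that the uniform distance between the empirical and true distribution functions is at least $\delta$ with probability at most $2e^{-2N\delta^2}$.

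As in [2], we compare the particle system with deterministic barriers. Here the barriers are built from the shifted minimal solutions $\Lambda^{\pm\varepsilon}$.

**Lemma 9.** *Fix a continuous $z$ and $\varepsilon>0$, and put $\delta=\varepsilon/\max f'$. With probability at least $1-4e^{-2N\delta^2}$,*
$$\Lambda^{-\varepsilon}_t-\varepsilon\le\hat\Lambda^N_t\le\Lambda^\varepsilon_t+\varepsilon\qquad\text{for all }t\ge0.$$

*Proof.* Let $\Gamma_N$ and $U_N^\ell$ be the objects of Section 2 for the empirical law of the $N$ paths $\xi_i+B^i+z$. The minimal solution for this law is $\hat\Lambda^N$.

*Upper bound.* Take $\ell=\Lambda^\varepsilon+\varepsilon$, so that $\Gamma[\ell]=\ell-\varepsilon$. Apply the inequality to $\tau^\ell$. Outside an event of probability at most $2e^{-2N\delta^2}$, we get $\Gamma_N[\ell]\le\ell$. Then $\hat\Lambda^N\le\ell$ by Lemma 1(a).

*Lower bound.* Take $\ell=\Lambda^{-\varepsilon}-\varepsilon$, with $\ell_{0-}=-\varepsilon$. Admissibility of $\Lambda^{-\varepsilon}$ for $Y+\varepsilon$ gives
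$$f(U^\ell(t,x))\ge x+\varepsilon\qquad\text{for }t\ge0,\ x\in[\ell_{t-},\ell_t].$$
Put $S=\tau^\ell+\max(Y_{\tau^\ell},-\varepsilon)$, with $S=\infty$ if $\tau^\ell=\infty$. The second summand lies in $[\ell_{\tau^\ell-},\ell_{\tau^\ell}]$. Considering separately the cases $\tau^\ell<t$, $\tau^\ell=t$ and $\tau^\ell>t$, we find
$$\{\tau^\ell<t\text{ or }Y_t\le x\}=\{S\le t+x\}\qquad\text{for }x\in[\ell_{t-},\ell_t].$$
Apply the inequality to $S$. Outside an event of probability at most $2e^{-2N\delta^2}$, we get $f(U_N^\ell(t,x))>x$ for all these $(t,x)$. Then $\hat\Lambda^N\ge\ell$ by Lemma 2. ∎

On the event of Lemma 9,
$$|\hat\Lambda^N-\Lambda|\le\Lambda^\varepsilon-\Lambda^{-\varepsilon}+\varepsilon.\tag{18}$$
In the setting of Theorem A, (3) gives $\int_0^T(\Lambda^\varepsilon_t-\Lambda^{-\varepsilon}_t)\,dt\le2C_T\,\varepsilon$. This proves (4), and it shows that (17) holds in this setting too.

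Now fix any $z$ satisfying (17). By the Borel–Cantelli lemma, almost surely, for each rational $\varepsilon>0$, (18) holds for all large $N$. Hence $\hat\Lambda^N\to\Lambda$ in $L^1_{\rm loc}$. For nondecreasing functions this implies convergence at every continuity point $t>0$ of the limit. In the setting of Theorem B, apply this conditionally on $W$. This proves Theorem C. ∎
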